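\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal{A}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\per{per}
\DeclareMathOperator\tr{tr}

\begin{document}

\title[Packing a sphere by many small caps]{Packing a sphere by many small caps: the second term in the Tammes problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Tammes problem asks for the largest angle $\theta_N$ by which $N$ points on the unit sphere can be separated. The leading asymptotic of $\theta_N$ is classical. We determine the exponent of the next term, showing that $\theta_N=(8\pi/(\sqrt3N))^{1/2}-N^{-5/6+o(1)}$. Thus an optimal packing by $N$ caps has $N^{2/3+o(1)}$ fewer caps than the hexagonal density would allow. We also prove the corresponding statement for $S^8$ and $S^{24}$. The matching construction on $S^2$ goes back to van der Waerden, while the earlier upper bounds account only for a bounded number of missing caps.
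\end{abstract}

\maketitle

\section{Introduction}

A \emph{spherical code} of angle $\theta$ is a subset of the unit sphere $S^d\subset\R^{d+1}$ whose points are at mutual angular distance at least $\theta$. Equivalently, it is the set of centres of a packing by caps of radius $\theta/2$. Let $A_d(\theta)$ be the largest size of such a code. Let $n_d$ be the largest number of points per unit volume in a $1$-separated subset of $\R^d$, and define the \emph{deficit} $\Delta_d(\theta)$ by
$$A_d(\theta)=n_d\,|S^d|\,\theta^{-d}\,(1-\Delta_d(\theta)).$$
The deficit tends to zero with $\theta$, and it measures the cost of curvature. One has $n_2=2/\sqrt3$. By the theorems of Viazovska \cite{viazovska} and of Cohn, Kumar, Miller, Radchenko and Viazovska \cite{ckmrv}, one also has $n_8=16$ and $n_{24}=2^{24}$.

The problem of Tammes \cite{tammes} is to find $A_2(\theta)$, or equivalently the largest angle $\theta_N$ of an $N$-point code on $S^2$. Exact solutions are known only for a few small $N$; see \cite{musin}, and \cite{saff} for the behaviour as $N\to\infty$. An inequality of Fejes T\'oth \cite{ft43} gives
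$$A_2(\theta)\le\frac{8\pi}{\sqrt3}\,\theta^{-2}+O(1),$$
and Robinson's refinement \cite{robinson} affects only the bounded term. In the other direction, Habicht and van der Waerden \cite{hw} showed that the main term is correct, and a construction of van der Waerden \cite{vdw} gives $\Delta_2(\theta)=O(\theta^{2/3})$. Constructions in higher dimensions appear in \cite{hz}. In terms of the number of missing caps, this leaves the whole range between $O(1)$ and $N^{2/3}$. We know of no earlier proof that this number is unbounded. Our result is that the upper end of the range has the correct exponent, and that the same happens in dimensions $8$ and $24$.

\begin{theorem}\label{main}
Let $d\in\{2,8,24\}$. There is a constant $C$ such that, for all sufficiently small $\theta$,
$$\theta^{2/3}\exp\big(-C\sqrt{\log(1/\theta)}\big)\le\Delta_d(\theta)\le C\theta^{2/3}.$$
\end{theorem}

Since $A_2(\theta_N)\ge N>A_2(\theta)$ for every $\theta>\theta_N$, it follows (with a new constant $C$) that for large $N$
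$$N^{-5/6}e^{-C\sqrt{\log N}}\le\Big(\frac{8\pi}{\sqrt3\,N}\Big)^{1/2}-\theta_N\le CN^{-5/6}.$$
The new content of Theorem \ref{main} is the lower bound on the deficit. We include a short proof of the upper bound for completeness.

Our argument resembles the scheme by which Tao \cite{tao} perfectly packed a square with squares of sidelength $n^{-t}$. There the pieces are grouped into large near-lattice blocks, so that the leftover from a block is governed by its perimeter and not by the number of its pieces. The induction follows a single statistic of the leftover: its total perimeter, modified by a small power weight that pays for constant losses. We borrow this weighting as bookkeeping, in an induction from fine scales to coarse ones that proves an obstruction. A very dense packing consists of small near-lattice blocks, with a leftover of small perimeter. We merge these blocks $K^d$ at a time into larger near-lattice blocks. The perimeter grows only by a factor independent of $K$, so a weighted perimeter does not grow at all, apart from a curvature term. On the other hand, the sphere cannot hold an accurate lattice block much more than $\theta^{-2/3}$ caps across. Hence the leftover cannot have been very small at the start.

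Some other ingredients have precedents. We control a block through distances measured along segments that avoid the defects. This is in the spirit of John \cite{john} and of Chambolle, Conti and Francfort \cite{ccf}, and uses the segment inequality of Cheeger and Colding \cite{cc}. Comparing a configuration with a reference lattice away from its defects is a standard approach to crystallization \cite{theil}. The small blocks come from Fejes T\'oth's cell inequality \cite{lagerungen} when $d=2$, and from the uniqueness argument of Cohn and Elkies \cite{ce} when $d=8,24$. Euclidean stability theorems in the latter dimensions were proved in \cite{brr}.

We have not removed the subpolynomial factor from the lower bound. The case $d=3$ is also left open, since we lack an analogue of Proposition \ref{find} there.

\section{Initial reductions}

Fix $d\in\{2,8,24\}$. Let $\Lambda\subset\R^d$ be the hexagonal, $E_8$ or Leech lattice, scaled to have minimal distance $1$. It has $n\coloneqq n_d$ points per unit volume. Let $\Gamma$ be the group of all isometries of $\R^d$, including translations, that preserve $\Lambda$.

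The notations $U=O(V)$, $U\ll V$ and $V\gg U$ all mean $|U|\le CV$, and $U\asymp V$ means $U\ll V\ll U$. The constant $C$ depends only on $d$ and on any indicated subscripts. It never depends on the parameters $R,K,h$ below.

Put $R\coloneqq1/\theta$, which we assume to be sufficiently large, and let $M$ be the $d$-sphere of radius $R$ with its geodesic distance. Codes of angle $\theta$ correspond to $1$-separated subsets of $M$. Write $\log_x$ for the inverse of the exponential map at $x\in M$. If $p,q\in B(x,\rho)$ with $\rho\le R$, then $\xi=\log_xp$ and $\xi'=\log_xq$ satisfy the standard estimates
\begin{gather}
\dist(p,q)\le|\xi-\xi'|\le(1+O(\rho^2/R^2))\dist(p,q),\label{lip}\\
\dist(p,q)^2=|\xi-\xi'|^2-\frac{|\xi|^2|\xi'|^2-\langle\xi,\xi'\rangle^2}{3R^2}+O(\rho^6/R^4).\label{taylor}
\end{gather}
A \emph{chart centred at $x$} is a map $g\circ\log_x$, where $g\colon T_xM\to\R^d$ is an affine isometry. By \eqref{lip}, such a chart changes distances in $B(x,\rho)$ by $O(\kappa(\rho))$, where
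$$\kappa(\rho)\coloneqq\rho^3/R^2.$$
For each $1\le h\le R$, fix a maximal $h$-separated set $Z_h\subset M$. Every point of $M$ is within $h$ of $Z_h$, and $\#Z_h\asymp(R/h)^d$.

We first prove the upper bound in Theorem \ref{main}. Let $\ell=R^{2/3}$. For $z\in Z_\ell$, let $V_z$ be the set of points in the Voronoi cell of $z$ at distance at least $1$ from its boundary. Each cell lies in $B(z,\ell)$ and has $O(1)$ faces, so the sets $V_z$ omit a fraction $O(1/\ell)$ of $M$. Place a random translate of $(1+C\ell^2/R^2)\Lambda$ in $T_zM$, and map its points in $\log_zV_z$ back to $M$. For a suitable $C$, \eqref{lip} shows that the union over $z$ is $1$-separated, and that its expected size is at least
$$n|M|\big(1-O(\ell^2/R^2)-O(1/\ell)\big)=n|M|\big(1-O(R^{-2/3})\big).$$

For the lower bound we use two parameters:
\begin{itemize}
\item The ratio between consecutive block sizes is $K\coloneqq\exp(\sqrt{\log R})$.
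\item The tolerance beyond which a block is discarded is $\tau\coloneqq K^{-d-2}$.
\end{itemize}

An \emph{atlas} $\cA$ at scale $h$ consists of a function $e\colon Z_h\to[0,\tau]$, together with a chart $\varphi_x$ centred at $x$ for each $x\in Z_h$ with $e(x)<\tau$. Such points $x$ are called \emph{regular}. We require that whenever $x,y$ are regular and $\dist(x,y)\le3h$, there is $\gamma\in\Gamma$ with
\begin{equation}\label{compat}
|\varphi_x-\gamma\varphi_y|\le e(x)+e(y)\quad\text{on }B(x,h).
\end{equation}
Informally, $x$ labels a block of size $h$, the set $\varphi_x^{-1}(\Lambda)$ is the lattice that this block follows, and $e(x)$ is its misfit. The irregular blocks form the leftover. The \emph{perimeter} of the atlas is
$$\per(\cA)\coloneqq R^{-d}\sum_{x\in Z_h}e(x)\,h^{d-1}.$$
It is the surface area of the blocks per unit volume, with each block counted in proportion to its misfit.

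The lower bound follows from two propositions.

\begin{proposition}[Merging near-lattice blocks]\label{merge}
Let $\cA$ be an atlas at scale $h\ge1$, put $r\coloneqq Kh$, and suppose that $\kappa(r)\le\tau$. Then:
\begin{itemize}
\item[(i)] there is an atlas $\cA'$ at scale $r$ with $\per(\cA')\ll\per(\cA)+r^2/R^2$;
\item[(ii)] $\per(\cA)\gg r^2/R^2$.
\end{itemize}
\end{proposition}

\begin{proposition}[Finding near-lattice blocks in a dense packing]\label{find}
Let $X\subset M$ be $1$-separated, with $\#X=n|M|(1-\Delta)$, and put $\Delta_+\coloneqq\max(\Delta,0)+1/R$. Then there is an atlas at scale $1$ with perimeter $O(\Delta_+)$.
\end{proposition}

Let us deduce the theorem. Let $C_0\ge2$ be an admissible constant in Proposition \ref{merge}(i), and define $\delta$ by $K^\delta=C_0$. Thus $\delta\asymp(\log R)^{-1/2}$. For an atlas at scale $h$, define the \emph{weighted perimeter}
$$\per_\delta(\cA)\coloneqq h^{-\delta}\per(\cA).$$
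In this notation, part (i) reads
\begin{equation}\label{mono}
\per_\delta(\cA')\le\per_\delta(\cA)+C_0\,r^{2-\delta}/R^2.
\end{equation}

Let $J\ge0$ be the largest integer with $\kappa(K^{J+1})\le\tau$, and put $h=K^J$. Apply Proposition \ref{find} to an optimal code to obtain an atlas $\cA_0$. Merging $J$ times gives an atlas $\cA_J$ at scale $h$. Summing the geometric series in \eqref{mono} and using part (ii), we get
$$K^2h^{2-\delta}/R^2\ll\per_\delta(\cA_J)\le\per(\cA_0)+O(h^{2-\delta}/R^2).$$
Since $K$ is large, the last term can be absorbed on the left. By the maximality of $J$ we have $K^2h>(\tau R^2)^{1/3}$, and clearly $h\le R$. Hence
$$\Delta_+\gg\per(\cA_0)\gg R^{-\delta}K^{-2}\tau^{2/3}R^{-2/3}=R^{-2/3}\exp\big(-O(\sqrt{\log R})\big).$$
The right side is far larger than $1/R$, so the same bound holds for $\Delta=\Delta_d(\theta)$. This proves Theorem \ref{main}, subject to the two propositions. They are proved in Sections \ref{sec-merge} and \ref{sec-find}.

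\begin{remark}
It is essential that $C_0$ does not depend on $K$. Simply chaining the estimates \eqref{compat} across a large block would cost an extra factor of $K$ in the perimeter, because a chain of blocks can bend. The gain comes from the fact that bending changes the distance between the ends of a straight chain only to second order.
\end{remark}

\section{Merging near-lattice blocks}\label{sec-merge}

We begin with two elementary lemmas. Fix a regular simplex $a_0,\dots,a_d$ in $\R^d$ with centre $0$ and circumradius $1/2$, and put $a_{d+1}=0$. Fix a small constant $c_1>0$ with the following property. Whenever $|\xi_i-a_i|\le c_1$ for $0\le i\le d+1$, the simplex $\xi_0,\dots,\xi_d$ has volume $\gg1$, and the barycentric coordinates of $\xi_{d+1}$ in it are all at least $1/(2d+2)$.

\begin{lemma}[Trilateration]\label{tri}
Let $\eps\le\rho$. Let $\xi_i,u_i\in\R^d$, for $0\le i\le d$, satisfy $|\xi_i-\rho a_i|\le c_1\rho$ and $\big||u_i-u_j|-|\xi_i-\xi_j|\big|\le\eps$. Then there is an isometry $g$ with $u_i=g\xi_i+O(\eps)$ for all $i$. Moreover, if $|\xi|\le10\rho$ and $\big||u-u_i|-|\xi-\xi_i|\big|\le\eps$ for all $i$, then $u=g\xi+O(\eps)$.
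\end{lemma}

\begin{proof}
Translate so that $\xi_0=u_0=0$. Polarization gives $\langle u_i,u_j\rangle=\langle\xi_i,\xi_j\rangle+O(\rho\eps)$. The linear map sending each $\xi_i$ to $u_i$ therefore has singular values $1+O(\eps/\rho)$, so it is within $O(\eps/\rho)$ of an orthogonal map $g$. Similarly $\langle u,u_i\rangle=\langle\xi,\xi_i\rangle+O(\rho\eps)$. Hence $\langle u-g\xi,g\xi_i\rangle=O(\rho\eps)$ for each $i$, which gives the last claim.
\end{proof}

\begin{lemma}[Comparing charts]\label{charts}
Let $\rho\le R/2$, and let $\varphi,\varphi'$ be charts centred at points of $B\coloneqq B(z,\rho)$.
\begin{itemize}
\item[(a)] On $B$, the chart $\varphi$ differs by $O(\kappa(\rho))$ from a chart centred at $z$.
\item[(b)] Suppose that $|\varphi-\varphi'|\le\eps$ on a set $E\subset B$. If $|E|\gg\rho^d$, then $|\varphi-\varphi'|\ll\eps+\kappa(\rho)$ on $B$. If $E$ is a ball of radius $h$, then $|\varphi-\varphi'|\ll(\rho/h)(\eps+\kappa(\rho))$ on $B$.
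\item[(c)] If $\gamma\in\Gamma$, and $|\gamma\varphi-\varphi|$ is less than a sufficiently small constant on some ball of radius $1$ in $B$, then $\gamma$ is the identity.
\end{itemize}
\end{lemma}

\begin{proof}
Both $\varphi$ and $\log_z$ preserve distances on $B$ up to $O(\kappa(\rho))$, so (a) follows from Lemma \ref{tri}. By (a), the difference $\varphi-\varphi'$ is an affine function of $\log_z$, up to an error $O(\kappa(\rho))$. The claims in (b) are clear for affine functions. Here we use that, by \eqref{lip}, the image of a ball under a chart contains a ball of the same radius. For (c), the linear parts of the elements of $\Gamma$ form a finite group, so $\gamma$ must be a translation. Nontrivial translations in $\Gamma$ have length at least $1$.
\end{proof}

We now prove Proposition \ref{merge}. Note that $r\le R^{2/3}$. For $p\in M$, let $x(p)$ be a nearest point of $Z_h$, with ties broken by a fixed ordering. Fix $z\in Z_r$, and put
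$$a(z)\coloneqq K^{1-d}\sum_{x\in Z_h\cap B(z,6r)}e(x).$$
Each $x$ contributes to $O(1)$ of these sums, so
\begin{equation}\label{asum}
R^{-d}r^{d-1}\sum_{z\in Z_r}a(z)\ll\per(\cA).
\end{equation}

\subsection{Choosing segments}

For $p,q\in B(z,5r)$, let $[p,q]$ be the geodesic segment joining them, and define
$$F(p,q)\coloneqq\sum_{x\in Z_h:\ \dist(x,[p,q])\le h}e(x).$$
We claim that if $p,q$ are independent and uniform in $B(z,5r)$, then
\begin{equation}\label{seg}
\mathbb EF(p,q)\ll a(z).
\end{equation}

For $1/2\le t\le1$ and fixed $p$, the map sending $q$ to the point a fraction $t$ of the way along $[p,q]$ is injective, with Jacobian $\asymp1$. The same holds for $t\le1/2$ with the roles of $p,q$ exchanged. So for each $x$, the length of $[p,q]\cap B(x,2h)$ has expectation $O(rK^{-d})$. If $\dist(x,[p,q])\le h$, then this length is at least $h/2$ unless $\dist(p,q)<h$, and the latter event has probability $O(K^{-d})$. Thus $x$ contributes to $F$ with probability $O(K^{1-d})$, which proves \eqref{seg}.

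Identify $T_zM$ with $\R^d$. For $0\le i\le d+1$, choose $p_i$ independently and uniformly among the points for which $\xi_i\coloneqq\log_zp_i$ satisfies $|\xi_i-ra_i|\le c_1r$. Each of these sets has measure $\gg r^d$. By \eqref{seg} and Markov's inequality, we can fix $p_0,\dots,p_{d+1}$ and a set $\Omega_z\subset B(z,5r)$ such that
\begin{gather}
F(p_i,p_j)\ll a(z)\quad(i\ne j),\qquad F(p_i,p)\ll a(z)\quad(i\le d,\ p\in\Omega_z),\label{cheap}\\
|B(z,5r)\setminus\Omega_z|\le|B(z,r)|/10.\label{most}
\end{gather}

\subsection{Gluing the charts}

Suppose that $a(z)\le c_2\tau$, where the constant $c_2>0$ is so small that all the values of $F$ in \eqref{cheap} are less than $\tau$. Then every point of $Z_h$ within $h$ of one of these segments is regular.

Form a graph on the regular points of $Z_h\cap B(z,6r)$ by joining points at distance at most $3h$. The points $x(q)$, with $q$ on any of the segments in \eqref{cheap}, all lie in one component $\mathcal C_z$. This component has $O(K^d)$ vertices.

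The condition \eqref{compat} is unaffected if each $\varphi_x$ is composed with an element of $\Gamma$. Working along a spanning tree of $\mathcal C_z$, choose charts $\tilde\varphi_x\in\Gamma\varphi_x$ so that \eqref{compat} holds with $\gamma=\mathrm{id}$ on every edge of the tree. By Lemma \ref{charts}(b), the two charts on such an edge differ by $O(K\tau)$ on $B(z,7r)$. Summing along the tree gives
\begin{equation}\label{crude}
|\tilde\varphi_x-\tilde\varphi_y|\ll K^{d+1}\tau=1/K\quad\text{on }B(z,7r),\text{ for all }x,y\in\mathcal C_z.
\end{equation}
By \eqref{crude} and Lemma \ref{charts}(c), the element $\gamma$ in \eqref{compat} is now the identity on \emph{every} edge $xy$ of $\mathcal C_z$. Another application of Lemma \ref{charts}(b) gives, for each edge,
\begin{equation}\label{edge}
|\tilde\varphi_x-\tilde\varphi_y|\ll e(x)+e(y)+\kappa(h)\quad\text{on }B(x,5h).
\end{equation}

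Define $u(p)\coloneqq\tilde\varphi_{x(p)}(p)$ whenever $x(p)\in\mathcal C_z$. We claim that for each segment $[p,q]$ in \eqref{cheap},
\begin{equation}\label{length}
\big||u(p)-u(q)|-\dist(p,q)\big|\ll\eta\coloneqq a(z)+\kappa(r)/K^2.
\end{equation}

We may assume $p\ne q$. Divide the segment by points $p=q_0,q_1,\dots,q_k=q$ into $k=\lceil\dist(p,q)/h\rceil\ll K$ equal pieces of length $s\le h$. If $k\ge2$, then $s\ge h/2$. Put
$$\phi_i\coloneqq\tilde\varphi_{x(q_i)},\qquad\eps_i\coloneqq e(x(q_i))+\kappa(h),\qquad v_i\coloneqq\phi_i(q_{i+1})-\phi_i(q_i).$$
Each point of $Z_h$ occurs $O(1)$ times among the $x(q_i)$. Therefore
$$S\coloneqq\sum_i\eps_i\ll F(p,q)+K\kappa(h)\ll\eta\ll\tau.$$
From \eqref{lip} and \eqref{edge} we have
$$|v_i|=s+O(\eps_i),\qquad u(q)-u(p)=\sum_{i<k}v_i+O(S).$$
This proves \eqref{length} if $k=1$, so let $k\ge2$.

A chart centred at $q_i$ maps the segment isometrically into a line. Hence Lemma \ref{charts}(a) gives $\phi_i(q_{i+1})-2\phi_i(q_i)+\phi_i(q_{i-1})=O(\kappa(h))$. With \eqref{edge}, this yields $v_i-v_{i-1}=O(\eps_{i-1}+\eps_i)$. So every $v_i$ makes an angle $O(S/s)$ with $v_0$. Projecting onto the direction of $v_0$, we find
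$$\sum_i|v_i|\ge\Big|\sum_iv_i\Big|\ge\sum_i|v_i|-O(kS^2/s).$$
Since $kS^2/s\ll K\tau S\le S$, the claim \eqref{length} follows.

Now apply Lemma \ref{tri} to the points $\xi_i$ and $u(p_i)$, using \eqref{length} and \eqref{lip}. We obtain a chart $\psi_z$ centred at $z$ such that
\begin{equation}\label{fine}
|u(p)-\psi_z(p)|\ll a(z)+\kappa(r)\quad\text{for }p\in\Omega_z\cup\{p_0,\dots,p_{d+1}\}.
\end{equation}
By \eqref{crude} and \eqref{fine}, each $\tilde\varphi_x$ with $x\in\mathcal C_z$ is within $O(1/K)$ of $\psi_z$ on $\Omega_z$. Lemma \ref{charts}(b) extends this to
\begin{equation}\label{coarse}
|\tilde\varphi_x-\psi_z|\ll1/K\quad\text{on }B(z,7r),\text{ for all }x\in\mathcal C_z.
\end{equation}

\subsection{The new atlas}

Let $C_1\ge1/c_2$ be a large constant, and put
$$e'(z)\coloneqq\min\big(\tau,\ C_1(a(z)+\kappa(r))\big).$$
If $e'(z)<\tau$ then $a(z)\le c_2\tau$, so the chart $\psi_z$ is defined. The perimeter bound in (i) follows from \eqref{asum}. It remains to verify \eqref{compat} at scale $r$.

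Let $z,z'$ be regular, with $\dist(z,z')\le3r$. By \eqref{most}, the set $E\coloneqq\Omega_z\cap\Omega_{z'}\cap B(z,r)$ has measure $\gg r^d$. For $p\in E$, the chart $\varphi_{x(p)}$ has been normalized twice, once for $z$ and once for $z'$. Let $\gamma_p\in\Gamma$ carry the second normalization to the first.

By \eqref{coarse}, we have $|\psi_z-\gamma_p\psi_{z'}|\ll1/K$ on all of $B(z,r)$. Lemma \ref{charts}(c) then shows that $\gamma_p=\gamma$ does not depend on $p$. By \eqref{fine},
$$|\psi_z-\gamma\psi_{z'}|\ll a(z)+a(z')+\kappa(r)$$
on $E$, and hence on $B(z,r)$ by Lemma \ref{charts}(b). For $C_1$ large enough, this is \eqref{compat}. Part (i) is proved.

\subsection{The curvature obstruction}

By \eqref{asum}, part (ii) will follow if $a(z)\gg\kappa(r)$ for every $z\in Z_r$. Since $\kappa(r)\le\tau$, we may assume that $a(z)\le c_2\kappa(r)$, so that the estimates above apply.

Let $\lambda_0,\dots,\lambda_d$ be the barycentric coordinates of $\xi_{d+1}$, and put $\lambda_{d+1}=-1$. Then $\sum\lambda_i=0$ and $\sum\lambda_i\xi_i=0$. By \eqref{fine},
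$$\sum_{i,j}\lambda_i\lambda_j|u(p_i)-u(p_j)|^2=-2\Big|\sum_i\lambda_iu(p_i)\Big|^2=O(\kappa(r)^2)=O(r^6/R^4).$$
On the other hand, \eqref{taylor} gives
$$\sum_{i,j}\lambda_i\lambda_j\dist(p_i,p_j)^2=-\frac{(\tr T)^2-\tr(T^2)}{3R^2}+O(r^6/R^4),$$
where
$$T\coloneqq\sum_{i=0}^{d+1}\lambda_i\,\xi_i\otimes\xi_i=\sum_{i=0}^d\lambda_i\,(\xi_i-\xi_{d+1})\otimes(\xi_i-\xi_{d+1}).$$
All the eigenvalues of $T$ are positive and $\asymp r^2$. As $d\ge2$, we have $(\tr T)^2-\tr(T^2)\gg r^4$.

By \eqref{length}, the two double sums differ by $O(r\eta)$. Thus $r^4/R^2\ll r\eta+r^6/R^4$. Since $r/R$ is small, this forces $\eta\gg\kappa(r)$. Since $K$ is large, we conclude that $a(z)\gg\kappa(r)$. This completes the proof of Proposition \ref{merge}.

\section{Finding near-lattice blocks in a dense packing}\label{sec-find}

We now prove Proposition \ref{find}. For $z\in M$, put $Y_z\coloneqq\log_z(X\cap B(z,R))$. By \eqref{lip}, this is a $1$-separated subset of $T_zM$.

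A \emph{copy} of $\Lambda$ is its image under an isometry. Two sets are \emph{$\eps$-close on $B$} if every point of either set that lies in $B$ is within $\eps$ of the other set. Let $m_\rho(x)$ be the infimum of those $\eps\le1/100$ for which $Y_x$ is $\eps$-close on $B(0,\rho)$ to a copy of $\Lambda$. If there is no such $\eps$, put $m_\rho(x)=1/100$.

Our aim is to bound $\sum_{x\in Z_1}m_\rho(x)$ linearly in $\Delta_+$. The first step is the following.

\begin{lemma}[Few defects and little stretching]\label{few}
We have
\begin{equation}\label{stretch}
\sum_{p,q\in X:\ 1\le\dist(p,q)\le1.1}(\dist(p,q)-1)\ll R^d\Delta_+.
\end{equation}
Moreover, for fixed $\rho,\eps>0$ and $R$ sufficiently large in terms of them,
\begin{equation}\label{defects}
\#\{x\in Z_1:m_\rho(x)>\eps\}\ll_{\rho,\eps}R^d\Delta_+.
\end{equation}
\end{lemma}

To prove \eqref{defects}, we will define nonnegative local energies $E_{\rho'}(x)$ with two properties.
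\begin{itemize}
\item[(E1)] For each fixed $\rho'$, we have $\sum_{x\in Z_1}E_{\rho'}(x)\ll_{\rho'}R^d\Delta_+$.
\item[(E2)] Suppose that, along a sequence of packings and points $x$, we have $R\to\infty$, $\rho'\to\infty$ and $E_{\rho'}(x)\to0$. If $Y_x$ converges locally to a set $Y$, then $Y$ is a copy of $\Lambda$.
\end{itemize}
Every sequence of $1$-separated sets has a locally convergent subsequence. So (E2) provides $\rho'$ and $\eps'>0$ such that, for large $R$, the inequality $m_\rho(x)>\eps$ implies $E_{\rho'}(x)\ge\eps'$. Then \eqref{defects} follows from (E1).

\subsection{Dimension two}

Fix $p\in X$, and consider the disc of radius $1/\sqrt3$ about $0$ in $T_pM$. For $y\in Y_p$ with $1\le|y|\le2/\sqrt3$, the bisector of $0$ and $y$ cuts a circular segment from this disc. Its half-angle is $\alpha_y=\arccos(\sqrt3|y|/2)\le\pi/6$, and its area is $H(\alpha_y)$, where $H(\alpha)\coloneqq(\alpha-\sin\alpha\cos\alpha)/3$.

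These segments have disjoint interiors, because an open disc of radius $1/\sqrt3$ cannot contain three $1$-separated points. In particular $\sum_y\alpha_y\le\pi$, and so
$$\omega(p)\coloneqq\Big(\pi-\sum_y\alpha_y\Big)+\sum_y\alpha_y\Big(\frac\pi6-\alpha_y\Big)\ge0.$$
The function $H(\alpha)/\alpha$ is strictly increasing on $[0,\pi/6]$, with positive derivative at $\pi/6$. Hence, for some constant $c>0$,
$$H(\alpha)\le\frac6\pi H(\pi/6)\,\alpha-c\,\alpha\Big(\frac\pi6-\alpha\Big).$$
Also $\pi/3-6H(\pi/6)=\sqrt3/2$. The part of the disc outside the segments therefore has area at least $\sqrt3/2+c'\omega(p)$, for a constant $c'>0$.

By \eqref{lip}, this area differs by $O(R^{-2})$ from the area of the part of $B(p,1/\sqrt3)$ that lies in the Voronoi cell of $p$ in $M$. Let $U$ be the set of points of $M$ at distance more than $1/\sqrt3$ from $X$. Summing over $p$ gives
$$|U|+\sum_{p\in X}\omega(p)\ll R^2\Delta_+.$$
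When $1\le|y|\le1.1$ we have $\alpha_y(\pi/6-\alpha_y)\gg|y|-1$, so \eqref{stretch} follows.

Define $E_{\rho'}(x)\coloneqq|U\cap B(x,\rho')|+\sum_{p\in X\cap B(x,\rho')}\omega(p)$. Then (E1) holds. In (E2), the limit $Y$ is nonempty because of the term involving $U$. Each point of $Y$ has six neighbours at distance exactly $1$ because of the terms $\omega(p)$, and these neighbours form a regular hexagon. So $Y$ contains a copy of $\Lambda$. It equals that copy, since the covering radius of $\Lambda$ is less than $1$.

\subsection{Dimensions eight and twenty-four}

Let $r_1=\sqrt2$ if $d=8$, and $r_1=2$ if $d=24$. After rescaling, the constructions of \cite{viazovska} and \cite{ckmrv} give a real radial Schwartz function $f$ on $\R^d$ with the following properties:
\begin{itemize}
\item $f(0)=n$, $\hat f(0)=1$, and $\hat f\ge0$ everywhere;
\item $f(y)\le0$ for $|y|\ge1$, with equality only if $r_1^2|y|^2$ is an even integer.
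\end{itemize}
We use the same symbol for a radial function and its profile.

Poisson summation gives
$$\sum_{v\in\Lambda}f(tv)=nt^{-d}\sum_{\xi\in\Lambda^*}\hat f(\xi/t).$$
At $t=1$, the sign conditions force every term with $v\ne0$ or $\xi\ne0$ to vanish. They also force the derivatives of these terms to vanish, except for the terms with $|v|=1$. Differentiating at $t=1$ therefore gives $f'(1)<0$. Since $f$ has no zero in $(1,1.1]$, we obtain
\begin{equation}\label{simple}
|f(t)|\gg t-1\quad\text{for }1\le t\le1.1.
\end{equation}

Fix a radial Schwartz function $\chi\ge0$ with $\int\chi=1$ and $\chi(0)>0$, such that $\hat\chi$ is supported in a ball about $0$ of radius at most $1$ on which $\hat f\ge1/2$. For $q\in M$, put
$$D(q)\coloneqq\sum_{p\in X}\chi(\dist(q,p))-n.$$

Let $\ell=\sqrt R$, and let $w(y)=w_0(|y|/\ell)$. Here $w_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $z\in M$, define the signed measure
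$$\nu_z\coloneqq\sum_{y\in Y_z}w(y)\delta_y-nw(y)\,dy$$
and the nonnegative quantities
$$P_z\coloneqq\sum_{y,y'\in Y_z:\ y\ne y'}w(y)w(y')|f(y-y')|,\qquad Q_z\coloneqq\int\hat f\,|\hat\nu_z|^2.$$
As $f$ is even with integral $1$, we have $f*w=w+O(\ell^{-2})$. Expanding $Q_z=\iint f(y-y')\,d\nu_z(y)\,d\nu_z(y')$ gives
$$P_z+Q_z=n\Big(n\int w^2-\sum_{y\in Y_z}w(y)^2\Big)+O(\ell^{d-2}).$$
The average of $\sum_{y\in Y_z}w(y)^2$ over $z\in M$ is $n(1-\Delta)(1+O(1/R))\int w^2$. Hence the average of $P_z+Q_z$ is $O(\ell^d\Delta_+)$.

On $B(z,\ell)$, the map $\log_z$ distorts distances by a factor $1+O(1/R)$. A pair of points of $X$ at bounded distance has weight $1$ in $P_z$ for a set of $z$ of measure $\gg\ell^d$. The bound on the average of $P_z$ therefore gives, for each fixed $\rho'$,
\begin{equation}\label{pairs}
\sum_{p,q\in X:\ 1\le\dist(p,q)\le2\rho'}|f(\dist(p,q))|\ll_{\rho'}R^d\Delta_+.
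\end{equation}
Together with \eqref{simple}, this proves \eqref{stretch}.

Next, Plancherel's theorem gives $\int|\chi*\nu_z|^2\le2Q_z$. For $|y|\le\ell/4$, the rapid decay of $\chi$ and its gradient gives $\chi*\nu_z(y)=D(\exp_zy)+O(1/R)$. Averaging over $z$, we obtain
\begin{equation}\label{dens}
\int_MD^2\ll R^d\Delta_+.
\end{equation}

Let $E_{\rho'}(x)$ be the sum of $|f(\dist(p,q))|$ over distinct $p,q\in X\cap B(x,\rho')$, plus $\int_{B(x,\rho')}D^2$. Then (E1) follows from \eqref{pairs} and \eqref{dens}.

In (E2), the limit $Y$ is $1$-separated, $f$ vanishes at all its nonzero differences, and
\begin{equation}\label{const}
\sum_{y\in Y}\chi(t-y)=n\quad\text{for all }t\in\R^d.
\end{equation}
In particular $Y$ has density $n=r_1^d$. Translate so that $0\in Y$. All squared distances in $r_1Y$ are even integers, so $r_1Y$ generates an even integral lattice $r_1L$ of full rank. Its covolume is at least $1$ by integrality, and at most $1$ because it contains a set of density $1$. So it is unimodular.

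By Poisson summation and the support of $\hat\chi$, the identity \eqref{const} also holds with $L$ in place of $Y$. Since $\chi\ge0$ and $\chi(0)>0$, it follows that $Y=L$. Finally, $E_8$ is the only even unimodular lattice in dimension $8$, and the Leech lattice is the only one in dimension $24$ with no vectors of length $\sqrt2$; see \cite{cs}. Thus $Y$ is a copy of $\Lambda$. This completes the proof of Lemma \ref{few}.

\subsection{Rigidity of the lattices}

We need the following standard properties of our three lattices \cite{cs}. The covering radius is less than $1$, and all inner products lie in $\frac14\mathbb Z$. The minimal vectors generate the lattice. For each minimal vector $w$, the minimal vectors at angle $\pi/3$ to $w$ span $\R^d$.

Fix a basis $b_1,\dots,b_d$ of $\Lambda$, and put $\rho_*\coloneqq1+\max_i|b_i|$ and $\rho_0\coloneqq\rho_*+5$.

\begin{lemma}[Nearby copies]\label{copies}
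Let $L,L'$ be copies of $\Lambda$, let $B$ be a ball of radius $\rho_*$, and let $\eps$ be sufficiently small. If every point of $L\cap B$ is within $\eps$ of $L'$, then there is an isometry $g$ with $gL=L'$ and $|gy-y|\ll\eps(1+\dist(y,B))$ for all $y$.
\end{lemma}

\begin{proof}
We may take $L=\Lambda$. The ball contains points $p,p+b_1,\dots,p+b_d$ of $L$. Let $p',p'+b_1',\dots,p'+b_d'$ be points of $L'$ within $\eps$ of them. The Gram matrices of the $b_i$ and of the $b_i'$ differ by $O(\eps)$ and have entries in $\frac14\mathbb Z$, so they are equal. Hence an isometry $g$ carries the first list of points to the second. It maps $L$ into $L'$, and onto $L'$ because the covolumes agree. The bound on $gy-y$ holds because this function is affine.
\end{proof}

An \emph{infinitesimal motion} is a map $p\mapsto Gp+b$ with $G$ skew-symmetric. We write $\partial_vu(p)\coloneqq u(p+v)-u(p)$.

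\begin{lemma}[Infinitesimal rigidity]\label{rigid}
For every $\rho$ there is $\rho'\ge\rho$ with the following property. Suppose that $u\colon\Lambda\cap B(0,\rho')\to\R^d$ satisfies $|\langle\partial_vu,v\rangle|\le\eps$, wherever this is defined, for every minimal vector $v$. Then on $\Lambda\cap B(0,\rho)$, the map $u$ differs by $O_\rho(\eps)$ from an infinitesimal motion.
\end{lemma}

\begin{proof}
Call $u$ a \emph{flex} if the hypothesis holds with $\eps=0$. We first show that a flex defined on all of $\Lambda$ is an infinitesimal motion.

Let $v,w$ be minimal vectors at angle $\pi/3$. They generate a triangular lattice. On each coset of it, the projection of $u$ to the plane of $v,w$ is an infinitesimal motion of that plane, because triangles are rigid and adjacent triangles share an edge. So $\langle\partial_w^2u,v\rangle=0$. For fixed $w$ these vectors $v$ span $\R^d$, and thus $\partial_w^2u=0$ for every minimal $w$.

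Apply this to $v$, $w$ and $w-v$. The first two equations show that $u(p+jv+kw)$ is a linear combination of $1,j,k,jk$, and the third removes the term $jk$. Thus $\partial_v\partial_wu=0$. Consequently there is a sublattice $\Lambda'$ of finite index under which all the functions $\partial_wu$ are periodic.

For $\lambda\in\Lambda'$, the function $\partial_\lambda u$ is invariant under all minimal vectors, and hence constant. So $u$ is the sum of a linear map and a periodic one. The periodic part is bounded and is annihilated by each $\partial_w^2$, so it is constant. Therefore $u(p)=Gp+b$, with $\langle Gv,v\rangle=0$ for all minimal $v$. Polarizing with the triple $v,w,w-v$ shows that $(G+G^T)w$ is orthogonal to a spanning set, for each minimal $w$. Hence $G$ is skew-symmetric.

Now fix $\rho$. The restrictions to $B(0,\rho)$ of flexes on $B(0,\rho')$ form a finite-dimensional space that decreases with $\rho'$. It therefore stabilizes, say to $W_\rho$. For $\tilde\rho>\rho$ the restriction map $W_{\tilde\rho}\to W_\rho$ is onto, so every element of $W_\rho$ extends to a flex on $\Lambda$. This proves the lemma for $\eps=0$. The general case follows because, on a finite-dimensional space, a linear map that vanishes on the kernel of a second linear map is bounded by a multiple of the second.
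\end{proof}

\subsection{Construction of the atlas}

Apply Lemma \ref{rigid} with $\rho=\rho_0+2$, and put $\rho_1\coloneqq\rho'+1$. Let $\sigma(x)$ be the part of the sum \eqref{stretch} in which $p,q\in B(x,\rho_1+1)$. We claim that for each $x\in Z_1$,
\begin{align}
m_{\rho_0}(x)&\ll\sigma(x)+m_{\rho_1}(x)^2+R^{-2},\label{improve}\\
m_{\rho_1}(x)&\ll R^{-2}+\sum_{x'\in Z_1\cap B(x,\rho_1+2)}m_{\rho_0}(x').\label{chain}
\end{align}
In each case we may assume that the right side is smaller than a small constant, since the left side is bounded.

For \eqref{improve}, put $\eps=m_{\rho_1}(x)+R^{-2}$, and let $L$ be a copy of $\Lambda$ that is $\eps$-close to $Y_x$ on $B(0,\rho_1)$. For $p\in L\cap B(0,\rho_1)$, write the nearby point of $Y_x$ as $p+u(p)$. For neighbouring points $p,p+v$, \eqref{lip} gives $|v+\partial_vu(p)|=1+O(\sigma(x)+R^{-2})$. Squaring, we get
$$\langle\partial_vu(p),v\rangle=O(\eps'),\qquad\eps'\coloneqq\sigma(x)+\eps^2+R^{-2}.$$
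Apply Lemma \ref{rigid} about a point of $L$ within distance $1$ of the origin. It shows that $u(p)=Gp+b+O(\eps')$ on $L\cap B(0,\rho_0+1)$, with $G$ skew-symmetric. Taking the least squares approximation, we may assume that $G,b=O(\eps)$. Then $p+u(p)=e^Gp+b+O(\eps')$. So $e^GL+b$ is $O(\eps')$-close to $Y_x$ on $B(0,\rho_0)$, which is \eqref{improve}.

For \eqref{chain}, let $\eps$ denote its right side. By Lemma \ref{charts}(a), each $x'$ in the sum provides a copy $L_{x'}\subset T_xM$ that is $O(\eps)$-close to $Y_x$ on $B(\log_xx',\rho_0-1)$. If $\dist(x',x'')\le3$, then $L_{x'}$ and $L_{x''}$ are $O(\eps)$-close on a ball of radius $\rho_*$. By Lemma \ref{copies}, they are then $O(\eps)$-close on $B(0,\rho_1+1)$. Every point of $B(x,\rho_1)$ is within $1$ of some $x'$ that is joined to $x$ by $O(1)$ such steps. So $L_x$ is $O(\eps)$-close to $Y_x$ on $B(0,\rho_1)$, which is \eqref{chain}.

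Put $\Sigma\coloneqq\sum_{x\in Z_1}m_{\rho_0}(x)$. Sum \eqref{improve} over $x$, using \eqref{stretch} for the terms $\sigma(x)$. Split the terms $m_{\rho_1}(x)^2$ according to whether $m_{\rho_1}(x)$ exceeds a fixed $\eps>0$. Using \eqref{defects} for the large terms and \eqref{chain} for the small ones, we obtain
$$\Sigma\le O(\eps)\,\Sigma+O_\eps(R^d\Delta_+).$$
Choosing $\eps$ to be a sufficiently small constant gives $\Sigma\ll R^d\Delta_+$.

Finally, for a large constant $C_2$, define
$$e(x)\coloneqq\min\big(\tau,\ C_2(m_{\rho_0}(x)+R^{-2})\big).$$
For regular $x$, choose a copy of $\Lambda$ that is $(m_{\rho_0}(x)+R^{-2})$-close to $Y_x$ on $B(0,\rho_0)$. Let $\varphi_x$ be a chart centred at $x$ that carries this copy to $\Lambda$.

Let $x,y$ be regular with $\dist(x,y)\le3$, and put $\eps=m_{\rho_0}(x)+m_{\rho_0}(y)+R^{-2}$. By Lemma \ref{charts}(a), there is an isometry $g$ with $\varphi_x=g\varphi_y+O(R^{-2})$ on $B(x,\rho_0+3)$. Both $\Lambda$ and $g\Lambda$ approximate the image of $X$ under $\varphi_x$, so they are $O(\eps)$-close on $B(\varphi_x(x),\rho_*)$. Lemma \ref{copies} gives an isometry $g'$ with $g'g\Lambda=\Lambda$ that moves the points of this ball by $O(\eps)$. Then $\gamma\coloneqq g'g$ lies in $\Gamma$, and $|\varphi_x-\gamma\varphi_y|\ll\eps$ on $B(x,1)$. For $C_2$ large enough, this is \eqref{compat}.

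We have constructed an atlas at scale $1$ with perimeter $O(R^{-d}\Sigma+R^{-2})=O(\Delta_+)$. This proves Proposition \ref{find}, and with it Theorem \ref{main}.

\end{document}
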